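\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DA}{{\rm DA}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Crit}{{\rm Crit}}
\newcommand{\Hess}{{\rm Hess}}
\newcommand{\mon}{{\rm mon}}
\newcommand{\Bti}{{\rm Bti}}
\DeclareMathOperator*{\colim}{colim}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Donaldson-Thomas Sheaves as Voevodsky Motives}
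\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We lift the Donaldson-Thomas perverse sheaf of an oriented quasi-projective d-critical locus to a constructible Voevodsky motive with rational coefficients, using rationally acyclic families of critical charts.
\end{abstract}
\maketitle

\section*{Introduction}
Let $X$ be an algebraic d-critical locus in the sense of D.~Joyce \cite{Joy}, so that $X$ is locally the critical scheme of a function $f$ on a smooth variety. The moduli spaces of stable sheaves on a Calabi-Yau threefold are of this type by \cite{PTVV}, \cite{BBJ}. If $X$ is oriented, the vanishing cycle sheaves of the functions $f$ can be glued to a perverse sheaf $P_X$, whose cohomology refines the Donaldson-Thomas invariant. This is due to C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce and B.~Szendr\H{o}i \cite{BBDJS}, see also \cite{KL}, and \cite{BBBJ} for the case of stacks.

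Since the work of M.~Kontsevich and Y.~Soibelman \cite{KS1}, \cite{KS2}, Donaldson-Thomas theory is expected to be motivic, and the problem is whether $P_X$ is the realization of a motive over $X$. Locally this holds by J.~Ayoub's theory of nearby cycles \cite{Ay1}. The classes of the local pieces were glued in a quotient of a Grothendieck ring of varieties in \cite{BJM}. B.~Hennion, J.~Holstein and M.~Robalo \cite{HHR} introduced a stack of local charts, and used it to glue the categories of matrix factorizations up to isotopy. More recently, nearby cycles of perverse Nori motives were studied in \cite{Ph}, and P.~Descombes and J.~Scholbach \cite{DS} proved the Thom-Sebastiani theorem for motivic sheaves. As far as we know, the global motive has not been constructed. The argument of \cite{BBDJS} does not apply to it. Perverse sheaves are glued by a cocycle condition because they have no negative extension groups, while the corresponding vanishing is unknown even for Tate motives over $\C$. Nor is it known that an equality of morphisms of motives can be checked after realization.

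We construct the motive for every quasi-projective $X$, and also for quotient stacks, see Theorems~\ref{T5.1} and \ref{T5.4}. No cocycle condition is used. We show instead that $X$ becomes a {\it global} critical locus on a sequence of smooth $X$-schemes whose fibers approximate the rationally acyclic space $Sp/O$, see Theorem~\ref{T4.2}. The vanishing cycle motives then descend along this sequence. The coefficients have to be rational in our argument, and the motive is characterized up to an isomorphism which we do not claim to be unique.

The idea of working over a space of charts is taken from \cite{HHR}, and its topology resembles that of generating functions in symplectic geometry, see \cite{ACGK}. The approximation by a sequence of smooth schemes is modeled on \cite{To}. Lemma~\ref{L2.1} is a global version of the local stabilization results of \cite[Section 2.3]{Joy}.

\tableofcontents

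\section{Vanishing cycles of motives} \label{S1}

We fix an algebraically closed subfield $k$ of $\C$. Schemes are quasi-projective over $k$ unless stated otherwise. Smooth schemes and smooth morphisms are assumed to have pure (relative) dimension. An {\it affine bundle} is a torsor under a vector bundle. By \cite{Jou}, every scheme carries an affine bundle whose total space is affine.

Let $\DA(Y)$ be the stable $\infty$-category of \'etale motives over $Y$ with rational coefficients, and $\Q=\Q_Y$ its unit, see \cite{Ay1}, \cite{Ay3}, \cite{CD}. These categories have the six operations, and satisfy localization and \'etale descent. The constructible objects are the compact ones. Constructibility is Zariski local and is preserved by the six operations, and for $Y={\rm Spec}\,k$ the constructible objects form Voevodsky's category ${\rm DM}_{\rm gm}(k,\Q)$. For a smooth morphism $u$, the functor $u^*$ has a left adjoint $u_\sharp$, which satisfies base change and the projection formula. If $u$ is an affine bundle, then $u_\sharp\Q=\Q$, and hence
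\begin{equation} \label{1.1}
\hbox{$u^*$ is fully faithful for an affine bundle $u$.}
\end{equation}
We denote by $\Bti$ the Betti realization. It commutes with the six operations on constructible objects \cite{Ay2}.

Let $f:U\to\A^1$ be a morphism, and $i:f^{-1}(0)\to U$ the inclusion. For $K\in\DA(U)$, let $\varphi_fK$ be the fiber of the canonical morphism from $i^*K$ to the nearby motive $\Psi_fK$ of \cite[Section 3.5]{Ay1}. We use the following properties from \cite[Chapter 3]{Ay1} and \cite[Section 4]{Ay2}. The functor $\varphi_f$ is exact, preserves constructibility, and commutes with Tate twists, smooth pull-backs and projective direct images. We have $\varphi_f\Q=0$ at the points where $f$ is smooth. On constructible objects, $\varphi_f$ realizes to the usual vanishing cycle functor, normalized so as to preserve perversity.

In order to keep track of the monodromy, let $t$ be the coordinate of $\Gm$, and put
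\begin{equation*}
\D(Y):=\DA(Y{\times}\Gm),\qquad\varphi^{\mon}(U,f):=\varphi_{f/t}\,\Q_{U\times\Gm}\in\D(f^{-1}(0)).
\end{equation*}
We write $u^*$, $u_\sharp$ also for the functors associated with $u{\times}{\rm id}_{\Gm}$. A perverse sheaf $P$ on $Y(\C)$ with an automorphism $T$ determines a monodromic complex $P^T$ on $Y(\C){\times}\C^*$. It is obtained by descending the pull-back of $P$ from $Y(\C){\times}\C$ by means of $T$. Its restriction to $t=1$ is $P$, and $P^T[1]$ is perverse. For $U$ smooth we have
\begin{equation} \label{1.2}
\Bti\,\varphi^{\mon}(U,f)[\dim U]\simeq\bigl(\Bti\,\varphi_f\Q_U[\dim U]\bigr)^T,
\end{equation}
where $T$ is the Milnor monodromy. Indeed, a choice of $\log t$ identifies the coverings which define the nearby cycles of $f$ and of $f/t$. This is the description of vanishing cycles by specialization, see \cite{Ve}, \cite[Section 2]{Sa}.

For an \'etale double covering $c:Y'\to Y$, the anti-invariant summand of $c_*\Q$ is called its {\it sign motive}. Its tensor square is $\Q$. If $q$ is a nondegenerate quadratic form on a vector bundle $E$, we denote by $\eps_q$ the sign motive of the covering formed by the square roots of $\det q$ in $\det E^\vee$. When the rank is even and positive, this covering also parametrizes the two families of maximal isotropic subspaces, since $\sqrt{-1}\in k$.

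The next proposition is the only case of the Thom-Sebastiani theorem that we need.

\begin{prop} \label{P1.1}
Let $f$ be a function on a smooth scheme $U$, and $q$ a nondegenerate quadratic form on a vector bundle $E$ of rank $2j$ over $U$. Regard $f{+}q$ as a function on the total space $E$, and $U$ as the zero section. Then
\begin{equation*}
\varphi^{\mon}(E,f{+}q)|_{f^{-1}(0)}\simeq\varphi^{\mon}(U,f)\otimes\eps_q(-j)[-2j].
\end{equation*}
\end{prop}

\begin{proof}
We may assume $j>0$. Since the rank is even, $\eps_{q/t}=\eps_q$. After replacing $(U,f,q)$ with $(U{\times}\Gm,f/t,q/t)$, it therefore suffices to prove the same formula for $\varphi_{f+q}\Q$ and $\varphi_f\Q$. Consider the family of quadrics
\begin{equation*}
\rho:\overline E:=\{q(z)=(\lambda-f)w^2\}\subset\PP(E\oplus\Oc){\times}\A^1\longrightarrow U{\times}\A^1,
\end{equation*}
where $\lambda$ is the coordinate of $\A^1$. The open subset $\{w\ne0\}$ is $E$, and $\lambda=f{+}q$ on it. The morphism $\rho$, and hence the function $\lambda$, is smooth where $z\ne0$. So $\varphi_\lambda\Q_{\overline E}$ is supported on $f^{-1}(0)\subset U$, and we get
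\begin{equation} \label{1.3}
\varphi_{f+q}\Q|_{f^{-1}(0)}\simeq\varphi_\lambda(\rho_*\Q)|_{f^{-1}(0)}.
\end{equation}
Let $C$ be the cone of the morphism $\bigoplus_{0\le i<2j}\Q(-i)[-2i]\to\rho_*\Q$ given by the powers of the hyperplane class. The source is annihilated by $\varphi_\lambda$, so we may replace $\rho_*\Q$ with $C$ in \eqref{1.3}.

Outside the graph $\Gamma\simeq U$ of $f$, the morphism $\rho$ is \'etale locally a product with a split smooth quadric of dimension $2j{-}1$. Thus $C$ vanishes there. Over $\Gamma$, it is the projective cone over the smooth quadric bundle $\rho':\{q=0\}\subset\PP(E)\to U$. The complement of the vertex is a line bundle over $\{q=0\}$, whose zero section is the hyperplane section $w=0$. It follows that $\rho_*\Q|_\Gamma=\Q\oplus\rho'_*\Q(-1)[-2]$, and
\begin{equation*}
C|_\Gamma\simeq{\rm Cone}\Bigl(\textstyle\bigoplus_{0\le i\le 2j-2}\Q(-i)[-2i]\to\rho'_*\Q\Bigr)(-1)[-2].
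\end{equation*}
\'Etale locally this is $\Q(-j)[-2j]$, generated by the difference of the two families of maximal isotropic subspaces. On a connected smooth scheme the mapping space from $\Q$ to itself is the discrete set of rational numbers. So \'etale descent gives $C|_\Gamma\simeq\eps_q(-j)[-2j]$, and \eqref{1.3} is isomorphic to $\varphi_f(\eps_q)(-j)[-2j]$. Finally $\varphi_f(\eps_q)\simeq\varphi_f\Q\otimes\eps_q$, as is seen by taking the anti-invariant part of $\varphi_fc_*c^*\Q\simeq c_*c^*\varphi_f\Q$ for the double covering $c$.
\end{proof}

\section{Comparison of critical charts} \label{S2}

We recall some notions from \cite[Section 2]{Joy}. If $X$ is a closed subscheme of a smooth scheme $W$ with ideal $I$, the sheaf
\begin{equation*}
{\mathcal S}_X:={\rm Ker}\bigl(d:\Oc_W/I^2\to\Omega^1_W/I\Omega^1_W\bigr)
\end{equation*}
is independent of $W$ and is functorial in $X$. Let $s$ be a global section of ${\mathcal S}_X$ whose image in $\Oc_{X_{\rm red}}$ is zero. A {\it chart} of $(X,s)$ is a smooth scheme $U$ containing $X$ together with a function $f$, such that $X=\Crit f$ as schemes and $f$ represents $s$. The pair $(X,s)$ is a {\it d-critical locus} if it has charts Zariski locally. In this case $(Y,u^*s)$ is also a d-critical locus for every smooth $u:Y\to X$, see \cite[Proposition 2.8]{Joy}.

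For a chart $(U,f)$ and a closed point $x\in X$, the Hessian of $f$ is nondegenerate on $T_xU/T_xX$. Its determinant identifies $(\det T^*_xX)^{\otimes2}$ with $(\det T^*_xU)^{\otimes2}$. By \cite[Theorem 2.28]{Joy}, there is a line bundle $K_X$ on $X_{\rm red}$ with fibers $(\det T_x^*X)^{\otimes2}$ such that, for every local chart, these identifications come from an isomorphism
\begin{equation*}
\iota_{U,f}:K_X\to K_U^{\otimes2}|_{X_{\rm red}}.
\end{equation*}
(Constant factors in $\iota_{U,f}$ play no role, since $k$ is algebraically closed.) An {\it orientation} is a square root $K_X^{1/2}$. For smooth $u:Y\to X$, the evident isomorphisms of fibers give $K_Y\simeq u^*K_X\otimes(\det\Omega^1_{Y/X})^{\otimes2}$, see \cite[Proposition 2.30]{Joy}. We orient $Y$ by $u^*K_X^{1/2}\otimes\det\Omega^1_{Y/X}$.

Let $X$ be an oriented d-critical locus. A {\it presentation} over $X$ is a triple $\alpha=(u,U,f)$, where $u:Y\to X$ is smooth, $(U,f)$ is a chart of the whole of $(Y,u^*s)$, and
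\begin{equation} \label{2.1}
\dim U-\dim u=2m\quad\hbox{is even.}
\end{equation}
We call $Y$ the {\it source} of $\alpha$. Condition \eqref{2.1} can always be achieved by adding the square of a new variable to $f$, and it allows us to avoid half Tate twists. Let $\eps_\alpha$ be the sign motive of the double covering of $Y$ formed by the isomorphisms $K_Y^{1/2}\to K_U|_{Y_{\rm red}}$ whose square is $\iota_{U,f}$. We define
\begin{equation} \label{2.2}
\Phi_\alpha:=\varphi^{\mon}(U,f)|_Y\otimes\eps_\alpha(m)[2m]\in\D(Y).
\end{equation}

If $v:U'\to U$ is smooth, then $(U',f{\circ}v)$ gives a presentation $v^*\alpha$ with source $v^{-1}(Y)$. If $(E,q)$ is as in Proposition~\ref{P1.1}, then $(E,f{+}q)$ gives a presentation $\alpha{\oplus}q$ with source $Y$. The pointwise description of $\iota$ shows that $\eps_{v^*\alpha}\simeq v^*\eps_\alpha$ and $\eps_{\alpha\oplus q}\simeq\eps_\alpha\otimes\eps_q$. By smooth base change and Proposition~\ref{P1.1}, we get
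\begin{equation} \label{2.3}
\Phi_{v^*\alpha}\simeq v^*\Phi_\alpha,\qquad\Phi_{\alpha\oplus q}\simeq\Phi_\alpha.
\end{equation}

Let $Z$ be a closed subscheme of an affine scheme $U$. An {\it \'etale neighborhood} of $Z$ is an affine scheme \'etale over $U$ in which the inverse image of $Z$ is isomorphic to $Z$. Every open subset containing $Z$ contains one. We use two lifting theorems, see \cite[Tags 07M7, 07M8]{St} and \cite{Ar}.

\smallskip\noindent
(L1) If $W\to U$ is smooth with $W$ affine, every section over $Z$ extends to an \'etale neighborhood of $Z$.

\smallskip\noindent
(L2) If $Z'\to Z$ is smooth with $Z'$ affine, it is the base change of a smooth morphism $U'\to U$ with $U'$ affine.

\begin{lem} \label{L2.1}
Let $(U_1,f_1)$, $(U_2,f_2)$ be charts of a d-critical locus $Y$, with $U_1,U_2$ affine. After replacing $U_1$ with an \'etale neighborhood of $Y$, there are an integer $l$ and a nondegenerate quadratic bundle $(E,q)$ on $U_1$ such that the charts
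\begin{equation*}
(E,f_1{+}q)\quad\hbox{and}\quad(W,G):=\bigl(U_2{\times}\A^{2l},\,f_2+\textstyle\sum_{i=1}^ly_iz_i\bigr)
\end{equation*}
become isomorphic on \'etale neighborhoods of $Y$, by an isomorphism inducing the identity on $Y$.
\end{lem}

\begin{proof}
Let $I$ be the ideal of $Y$ in $U_1$, with generators $a_1,\dots,a_l$. By (L1) we may assume that the identity of $Y$ extends to $\theta:U_1\to U_2$. Since $f_1$ and $\theta^*f_2$ represent the same section of ${\mathcal S}_Y$, we have $f_1-\theta^*f_2=\sum_ia_ib_i$ with $b_i\in I$. Put
\begin{equation*}
\Theta:=(\theta,a,b):U_1\to W,\qquad\hbox{so that}\quad\Theta^*G=f_1.
\end{equation*}
The differential of $\Theta$ is injective at each point $y\in Y$, because the kernel of $da$ is $T_yY$, and $d\theta$ is injective on it. Shrinking $U_1$, we may assume that $E:=\Theta^*T_W/T_{U_1}$ is a vector bundle and $T_{U_1}$ is a subbundle.

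The image of $\Theta^*dG:\Theta^*T_W\to\Oc_{U_1}$ is contained in $I$, and its restriction $df_1$ to $T_{U_1}$ already has image $I$. Hence the kernel of $\Theta^*dG$ maps onto $E$. As $U_1$ is affine, we can choose a splitting
\begin{equation*}
\sigma:E\to\Theta^*T_W\qquad\hbox{with}\quad\Theta^*dG\circ\sigma=0.
\end{equation*}
Let $J$ be the ideal of the zero section in the total space $E$. The pair $(\Theta,\sigma)$ defines a morphism to $W$ from the subscheme defined by $J^2$. By (L1) it extends to $\Xi:E'\to W$, where $E'$ is an \'etale neighborhood of this subscheme. The morphism $\Xi$ is \'etale along $U_1$ since $\sigma$ is a splitting, and $\Xi^*G-f_1\in J^2\Oc_{E'}$ by the choice of $\sigma$. We can therefore write
\begin{equation*}
\Xi^*G=f_1+\tilde q(\xi),
\end{equation*}
where $\tilde q$ is a quadratic form on the pull-back of the bundle $E$ to $E'$, and $\xi$ is the tautological section.

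Let $q$ be the restriction of $\tilde q$ to $U_1$. At $y\in Y$, the Hessian of $\Xi^*G$ is the direct sum of those of $f_1$ and $q$. The kernels of the Hessians of $\Xi^*G$ and $f_1$ both have dimension $\dim T_yY$. So $q$ is nondegenerate along $Y$, and after shrinking, $q$ and $\tilde q$ are nondegenerate everywhere. The scheme of isometries from $\tilde q$ to the pull-back of $q$ is smooth and affine over $E'$, and has the identity as a section over $U_1$. Applying (L1) once more, we may assume that there is an automorphism $S$ of the bundle on $E'$ with $\tilde q=q\circ S$ and $S|_{U_1}={\rm id}$. Then $S\xi:E'\to E$ is \'etale along $U_1$, and pulls $f_1{+}q$ back to $\Xi^*G$. It remains to shrink $E'$ around $Y$.
\end{proof}

\begin{lem} \label{L2.2}
Let $\alpha=(u,U,f)$ be a presentation with source $Y$. There is an affine bundle $\widetilde Y\to Y$ with the following property. For every affine scheme $Y'$ smooth over $\widetilde Y$, there is a presentation $\alpha'=(u',U',f')$, with $u'$ the composition $Y'\to X$ and with $U'$ affine, such that $\Phi_{\alpha'}$ is isomorphic to the pull-back of $\Phi_\alpha$.
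\end{lem}

\begin{proof}
Take an affine bundle $\widetilde U\to U$ with $\widetilde U$ affine, and let $\widetilde Y$ be its restriction to $Y$. Lift $Y'\to\widetilde Y$ to $U'\to\widetilde U$ by (L2), discarding the components of other relative dimensions. Then apply \eqref{2.3}.
\end{proof}

\begin{prop} \label{P2.3}
Let $\alpha_1,\alpha_2$ be presentations over $X$ with sources $Y_1,Y_2$. Then the pull-backs of $\Phi_{\alpha_1}$ and $\Phi_{\alpha_2}$ to $Y_1{\times}_XY_2$ are isomorphic.
\end{prop}

\begin{proof}
Let $Y'$ be an affine scheme which is an affine bundle over $\widetilde Y_1{\times}_X\widetilde Y_2$. By \eqref{1.1} it suffices to find an isomorphism on $Y'$. By Lemma~\ref{L2.2} we may thus assume that $\alpha_a=(u,U_a,f_a)$ with the same $u$ and with $U_a$ affine. The bundle $E$ of Lemma~\ref{L2.1} has rank $\dim U_2+2l-\dim U_1$, which is even by \eqref{2.1}. So Lemma~\ref{L2.1} and \eqref{2.3} give $\Phi_{\alpha_1}\simeq\Phi_{\alpha_2}$.
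\end{proof}

\section{Acyclic towers} \label{S3}

A {\it tower} over a scheme $X$ is a sequence of smooth morphisms $\pi_d:C_d\to X$ together with $X$-morphisms $a_d:C_d\to C_{d+1}$. Put
\begin{equation*}
T_d:=\pi_{d\sharp}\Q,\qquad R_d:={\rm fib}(T_d\to\Q_X).
\end{equation*}
We say that the tower is {\it acyclic} if $\colim_dR_d=0$. This property is stable under base change. By localization, it can be checked on the strata of a finite stratification of $X$ by reduced locally closed subschemes.

Suppose we are given $K_d\in\DA(C_d)$ and isomorphisms $K_d\simeq a_d^*K_{d+1}$. By adjunction we get morphisms $\pi_{d\sharp}K_d\to\pi_{d+1\,\sharp}K_{d+1}$, and we set
\begin{equation} \label{3.1}
K_\infty:=\colim_d\pi_{d\sharp}K_d\in\DA(X).
\end{equation}
The isomorphism class of a sequential colimit depends only on the diagram in the homotopy category. The formation of $K_\infty$ commutes with base change.

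\begin{prop} \label{P3.1}
Assume that the tower is acyclic. Let $L\in\DA(X)$, and assume that $K_d$ is isomorphic to $\pi_d^*L$ for every $d$, no compatibility being required. Then $K_\infty\simeq L$. In particular, two objects of $\DA(X)$ are isomorphic if their pull-backs to every $C_d$ are isomorphic.
\end{prop}

\begin{proof}
The $R_d$ are compact and their colimit is zero. Passing to a subsequence, we may assume that all the morphisms $R_d\to R_{d+1}$ vanish. Then $\Q\to R_{d+1}[1]$ vanishes, since it factors through $R_d[1]$, and $T_{d+1}\to\Q$ has a section. After dropping the first term, the ring homomorphism
\begin{equation*}
\pi_d^*:\End(L)\to\End(\pi_d^*L)=\Hom(T_d\otimes L,L)
\end{equation*}
is thus injective for every $d$. For $\psi:T_{d+1}\otimes L\to L$, the restriction of $\psi$ to $R_d\otimes L$ is zero, so that $a_d^*\psi$ belongs to the image of $\End(L)$. Applying this to an automorphism and its inverse, we see that
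\begin{equation} \label{3.2}
a_d^*\Aut(\pi_{d+1}^*L)=\pi_d^*\Aut(L)\simeq\Aut(L).
\end{equation}
Let $I_d$ be the set of those isomorphisms $K_d\to\pi_d^*L$ which are restrictions of isomorphisms $K_{d+1}\to\pi_{d+1}^*L$. It is nonempty by assumption, and it is a torsor under $\Aut(L)$ by \eqref{3.2}. The restriction maps $I_{d+1}\to I_d$ are equivariant, hence bijective. So there is a compatible system of isomorphisms $K_d\simeq\pi_d^*L$, and
\begin{equation*}
K_\infty\simeq\colim_d\,T_d\otimes L\simeq L.
\end{equation*}
For the last assertion, take for $K_d$ the pull-back of the second object.
\end{proof}

From now on the index $d$ runs over the positive even integers. Let $\Lambda_d$ be the Grassmannian of Lagrangian subspaces of the standard symplectic space of dimension $2d$, and $V$ its tautological bundle of rank $d$. For $r\ge0$, let
\begin{equation*}
B_{r,d}\to\Lambda_d
\end{equation*}
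be the bundle of nondegenerate quadratic forms on $\Oc^r\oplus V$. We define $B_{r,d}\to B_{r,d+2}$ by adding a fixed Lagrangian plane to $V$, and the form $z_1z_2$ on this plane to the quadratic form. All these varieties and morphisms are defined over the rational numbers.

\begin{prop} \label{P3.2}
For every $r$, the tower $(B_{r,d})_d$ over ${\rm Spec}\,k$ is acyclic.
\end{prop}

\begin{proof}
We may work over the field of rational numbers. We first show that $T_d$ is a mixed Tate motive. Up to twist and shift, it is the direct image of $\Q$ with compact supports, so we can use stratifications. Let $N_n$ be the variety of nondegenerate quadratic forms in $n$ variables. In the affine space of all forms, those of rank $j$ make up a bundle over a Grassmannian with fiber $N_j$, which is trivial over each Schubert cell. By induction $N_n$ has a mixed Tate motive. The same then holds for $B_{r,d}$, which is a trivial $N_{r+d}$-bundle over each Schubert cell of $\Lambda_d$.

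By Borel's computation of $K$-groups, over the rational numbers we have
\begin{equation} \label{3.3}
\Hom(\Q,\Q(j)[i])=0\quad\hbox{for}\,\,\,i\ne0,1.
\end{equation}
The mixed Tate motives have a bounded $t$-structure whose heart consists of the successive extensions of the $\Q(j)$, see \cite{Le}, \cite[Section 1]{DG}. The functor $\Bti$ is $t$-exact and annihilates no nonzero object of the heart. Since $\Bti\,R_d$ computes reduced homology, Lemma~\ref{L3.3} below shows that $R_d$ is concentrated in degrees $\le2-d$. For fixed $d$ the object $R_d$ is bounded, and \eqref{3.3} gives $\Hom(R_d,R_{d'})=0$ for $d'\gg d$. Thus the colimit of the $R_d$ is zero.
\end{proof}

\begin{lem} \label{L3.3}
We have $\widetilde H_i(B_{r,d}(\C),\Q)=0$ for $i<d-2$.
\end{lem}

\begin{proof}
In terms of compact groups, $\Lambda_d(\C)=Sp(d)/U(d)$, and $B_{r,d}(\C)$ is homotopy equivalent to
\begin{equation*}
Sp(d)\times_{U(d)}\bigl(U(r{+}d)/O(r{+}d)\bigr).
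\end{equation*}
The inclusions $O(d)\subset O(r{+}d)$ and $U(d)\subset U(r{+}d)$ induce isomorphisms on $\pi_i$ for $i<d-1$. We may therefore assume $r=0$. The space is then $Sp(d)/O(d)$, and it is enough to treat its double covering, which is the homotopy fiber of
\begin{equation*}
BSO(d)\to BSp(d).
\end{equation*}
In degrees $<d$, the rational cohomology of either classifying space is the polynomial ring on the even components ${\rm ch}_2,{\rm ch}_4,\dots$ of the Chern character of the standard complex representation. The standard representation of $Sp(d)$ restricts to two copies of that of $SO(d)$, so each generator is sent to twice the corresponding generator. The map is thus a rational homology isomorphism in degrees $<d$. The two classifying spaces and the fiber are simply connected, and we conclude by the rational Whitehead and Hurewicz theorems.
\end{proof}

\section{Families of critical charts} \label{S4}

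Let $(Z,s)$ be a d-critical locus, embedded as a closed subscheme in a smooth scheme $W$, and let $F$ be a function on $W$ representing $s$. Then $Z\subset\Crit F$. For a closed point $z\in Z$, the Hessian of $F$ induces a quadratic form on $T_zW/T_zZ$.

\begin{lem} \label{L4.1}
We have $Z=\Crit F$ near $z$ if and only if this form is nondegenerate.
\end{lem}

\begin{proof}
The form is nondegenerate if and only if $T_z\Crit F=T_zZ$, so the condition is necessary. Assume that it holds. Near $z$, choose a smooth subscheme $U\subset W$ containing $\Crit F$ with $T_zU=T_zZ$. On such a minimal embedding of a d-critical locus, every function representing $s$ gives a chart near $z$, see \cite[Proposition 2.7]{Joy}. Hence $\Crit F\subset\Crit(F|_U)=Z$ near $z$.
\end{proof}

\begin{thm} \label{T4.2}
Let $(X,s)$ be a d-critical locus. There is an acyclic tower $\pi_d:C_d\to X$ such that each $\pi_d$ is surjective with connected fibers, and each $(C_d,\pi_d^*s)$ has a global chart $(W_d,F_d)$ with $\dim W_d-\dim\pi_d$ even.
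\end{thm}

\begin{proof}
Take an affine bundle $X'\to X$ with $X'$ affine, and embed $X'$ in $\A^n$, where $n$ has the same parity as the relative dimension of $X'\to X$. Let $h=(h_1,\dots,h_l)$ be generators of the ideal of $X'$. Since $X'$ is affine, the pull-back of $s$ is represented by a polynomial $g$.

Let $Q_d\to\Lambda_d$ be the vector bundle of all quadratic forms on $\Oc^l\oplus V$, and $E_d\to Q_d$ the total space of the pull-back of $V$. We write the points of $E_d$ as $(V,q,v)$ with $v\in V$. On $\A^n{\times}E_d$ define
\begin{equation} \label{4.1}
F_d(x,V,q,v):=g(x)+q\bigl(h(x),v\bigr).
\end{equation}
The subscheme $Z_d:=\{h=0,\,v=0\}=X'{\times}Q_d$ is smooth over $X$, so it is a d-critical locus. Its structure is represented by $F_d$, because $F_d-g$ belongs to the square of its ideal. Let $W_d\subset\A^n{\times}E_d$ be the largest open subset on which $\Crit F_d$ coincides with $Z_d$, and put
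\begin{equation*}
C_d:=Z_d\cap W_d.
\end{equation*}
Then $(W_d,F_d)$ is a chart of $C_d$, and the parity condition holds by the choice of $n$.

We now describe $C_d$. Stratify $X'$ by reduced locally closed subschemes $S$ on which the image $N\subset\Oc_S^l$ of $dh$ is a trivial subbundle, of rank $r$ say. Its fiber at $x$ is $T_x\A^n/T_xX'$, so $\frac12\Hess\,g$ induces a quadratic form $b$ on $N$. At a closed point $(x,V,q)$ of $S{\times}Q_d$, the normal space of $Z_d$ is $N_x\oplus V$, and the form induced on it by $\frac12\Hess\,F_d$ is
\begin{equation} \label{4.2}
b_x+q|_{N_x\oplus V}.
\end{equation}
By Lemma~\ref{L4.1}, the point belongs to $C_d$ exactly when \eqref{4.2} is nondegenerate. This shows first that adding a fixed Lagrangian plane with the form $z_1z_2$ maps $C_d$ into $C_{d+2}$, so that we have a tower. Moreover, \eqref{4.2} is a surjective affine linear function of $q$. It therefore defines an affine bundle
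\begin{equation*}
C_d{\times}_{X'}S\longrightarrow S{\times}B_{r,d},
\end{equation*}
compatible with the transition morphisms. By Proposition~\ref{P3.2} the tower is acyclic over each $S$, hence over $X'$, and hence over $X$. Finally, each fiber of $\pi_d$ is a nonempty open subset of the product of $Q_d$ with an affine space, and is connected.
\end{proof}

\begin{rem} \label{R4.3}
The choice of $\Lambda_d$ matters. If $V$ were a fixed vector space, the fibers would approximate $U/O$. If $V$ ran over an ordinary Grassmannian, they would approximate $BO$. Neither space is rationally acyclic.
\end{rem}

\section{Donaldson-Thomas motives} \label{S5}

Let $X$ be an oriented d-critical locus. By \cite[Theorem 6.9]{BBDJS} there is a perverse sheaf $P_X$ on $X(\C)$ with an automorphism $T$. On a local chart $(U,f)$ it is the perverse sheaf of vanishing cycles of $f$, twisted by the double covering of the square roots of $\iota_{U,f}$, and $T$ is the Milnor monodromy if $\dim U$ is even. For smooth $u:Y\to X$ there is an isomorphism $u^*P_X[\dim u]\simeq P_Y$, given locally by smooth base change for vanishing cycles, see \cite[Proposition 4.5]{BBBJ}. Together with \eqref{1.2}, this implies
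\begin{equation} \label{5.1}
\Bti\,\Phi_\alpha\simeq u^*P_X^T\qquad\hbox{for every presentation}\,\,\,\alpha=(u,U,f).
\end{equation}

\begin{thm} \label{T5.1}
Let $X$ be an oriented quasi-projective d-critical locus over $k$. There is a constructible motive $\Phi_X\in\D(X)$ with the following properties.

\smallskip\noindent
{\rm(a)} For every presentation $\alpha=(u,U,f)$ over $X$ we have $u^*\Phi_X\simeq\Phi_\alpha$. This applies in particular to every chart of even dimension on an open subset of $X$.

\smallskip\noindent
{\rm(b)} We have $\Bti\,\Phi_X\simeq P_X^T$. In particular $\Phi_X|_{t=1}\in\DA(X)$ realizes to $P_X$.

\smallskip\noindent
Property {\rm(a)} determines $\Phi_X$ up to isomorphism.
\end{thm}

\begin{proof}
Take the tower of Theorem~\ref{T4.2}, and let $K_d\in\D(C_d)$ be the motive \eqref{2.2} of the presentation $(\pi_d,W_d,F_d)$. By Proposition~\ref{P2.3}, the pull-backs of $K_d$ and $K_{d+2}$ to $C_d{\times}_XC_{d+2}$ are isomorphic. Restricting to the graph of the transition morphism $a_d$, we get an isomorphism $K_d\simeq a_d^*K_{d+2}$. Choose one for each $d$, and define as in \eqref{3.1}
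\begin{equation*}
\Phi_X:=\colim_d\pi_{d\sharp}K_d.
\end{equation*}

Let $\alpha$ be a presentation with source $Y$. The tower $Y{\times}_XC_d$ over $Y$ is acyclic, and so is its product with $\Gm$. By base change, $u^*\Phi_X$ is the object \eqref{3.1} formed from the pull-backs of the $K_d$ to this tower. By Proposition~\ref{P2.3}, each of these is isomorphic to the pull-back of $\Phi_\alpha$. So Proposition~\ref{P3.1} gives (a). Since $X$ is covered by charts of even dimension, $\Phi_X$ is constructible. Two objects satisfying (a) have isomorphic pull-backs to every $C_d$, and the uniqueness follows from the last assertion of Proposition~\ref{P3.1}.

For (b), fix $d$. By (a) and \eqref{5.1} we have $\pi_d^*\Bti\,\Phi_X\simeq\pi_d^*P_X^T$. As $\pi_d$ is smooth and surjective, $\Bti\,\Phi_X[1]$ is perverse. As its fibers are connected, $\pi_d^*[\dim\pi_d]$ is fully faithful on perverse sheaves, see \cite[Proposition 4.2.5]{BBD}. The isomorphism therefore descends to $X{\times}\Gm$.
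\end{proof}

\begin{cor} \label{C5.2}
If $u:Y\to X$ is smooth of relative dimension $2e$, then $\Phi_Y\simeq u^*\Phi_X(e)[2e]$.
\end{cor}

\begin{proof}
A presentation over $Y$ is also one over $X$, with the integer $m$ of \eqref{2.1} decreased by $e$. So the right-hand side has property (a) for $Y$.
\end{proof}

\begin{cor} \label{C5.3}
For $X$ as in Theorem~{\rm\ref{T5.1}}, there are objects of ${\rm DM}_{\rm gm}(k,\Q)$, determined by the oriented d-critical locus up to isomorphism, whose Betti realizations are $R\Gamma(X(\C),P_X)$ and $R\Gamma_c(X(\C),P_X)$.
\end{cor}

\begin{proof}
Apply $p_*$ and $p_!$ to $\Phi_X|_{t=1}$, where $p:X\to{\rm Spec}\,k$.
\end{proof}

This covers the Donaldson-Thomas cohomology of the moduli schemes of stable sheaves on a complex projective Calabi-Yau threefold, see \cite{BBJ} for the d-critical structures and \cite{JU} for the orientations. To include semistable sheaves and quiver representations, we need stacks.

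Let $\X=[Z/GL_n]$, where $Z$ is a scheme with an equivariant ample line bundle. A d-critical structure and an orientation on $\X$ consist of compatible such structures on all the schemes smooth over $\X$, see \cite[Section 2.8]{Joy}. Presentations over $\X$ and their motives are defined as in Section~\ref{S2}, and Lemma~\ref{L2.2} remains valid. The perverse sheaf $P_\X$ of \cite[Theorem 4.8]{BBBJ} satisfies $u^*P_\X[\dim u]\simeq P_Y$ for smooth $u:Y\to\X$. The category $\D(\X)$ is defined by descent, see for instance \cite{RS}. For representable smooth morphisms, $u_\sharp$ exists and satisfies base change.

\begin{thm} \label{T5.4}
Let $\X=[Z/GL_n]$ be an oriented d-critical stack as above. There is a motive $\Phi_\X\in\D(\X)$ having properties {\rm(a)} and {\rm(b)} of Theorem~{\rm\ref{T5.1}}.
\end{thm}

\begin{proof}
For even $d\ge n$, let $S_d$ be the variety of injective linear maps $k^n\to k^d$. The quotient $Z_d:=(Z{\times}S_d)/GL_n$ is a quasi-projective scheme, see \cite[Proposition 23]{EG}. The morphism $p_d:Z_d\to\X$ is smooth and surjective of relative dimension $nd$, with connected fibers. The inclusion $S_d\to S_{d+2n}$ is $\A^1$-homotopic to a constant map by $A\mapsto((1{-}\lambda)A,\lambda\,{\rm id},0)$. So the tower $Y{\times}_\X Z_d$ is acyclic for every scheme $Y$ over $\X$, since it is $Y{\times}S_d$ locally on $Y$.

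Put $K_d:=\Phi_{Z_d}(-nd/2)[-nd]$. By Corollary~\ref{C5.2}, the pull-backs of $K_d$ and $K_{d+2}$ to $Z_d{\times}_\X Z_{d+2}$ are isomorphic. We can thus define $\Phi_\X:=\colim_dp_{d\sharp}K_d$ as before.

Let $\alpha$ be a presentation over $\X$ with source $Y$. Take $\widetilde Y$ as in Lemma~\ref{L2.2}, and an affine scheme $Y'$ which is an affine bundle over $\widetilde Y{\times}_\X Z_d$. The presentation $\alpha'$ given by that lemma is also a presentation over $Z_d$, with $m$ increased by $nd/2$. By Theorem~\ref{T5.1}\,(a) for $Z_d$, the pull-backs of $K_d$ and $\Phi_\alpha$ to $Y'$ are isomorphic. The same then holds on $Y{\times}_\X Z_d$ by \eqref{1.1}, and (a) follows from Proposition~\ref{P3.1}.

Property (a) and the uniqueness in Theorem~\ref{T5.1} give $p_d^*\Phi_\X\simeq K_d$. Hence $p_d^*\Bti\,\Phi_\X\simeq p_d^*P_\X^T$. The full faithfulness used in the proof of Theorem~\ref{T5.1} holds for $p_d$ by smooth descent, and we obtain (b).
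\end{proof}

\end{document}
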